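\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\1}{{\bf 1}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\ee}{{\rm e}}
\newcommand{\ie}{{\rm i}}
\newcommand{\de}{{\rm d}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\Bc}{{\mathcal B}}
\newcommand{\dg}{{\mathfrak d}}
\renewcommand{\gg}{{\mathfrak g}}
\newcommand{\hg}{{\mathfrak h}}
\newcommand{\ig}{{\mathfrak i}}
\newcommand{\kg}{{\mathfrak k}}
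\newcommand{\Lg}{{\mathfrak l}}
\newcommand{\pg}{{\mathfrak p}}
\newcommand{\qg}{{\mathfrak q}}
\newcommand{\wg}{{\mathfrak w}}
\newcommand{\yg}{{\mathfrak y}}
\newcommand{\zg}{{\mathfrak z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Infinite-dimensional Riemannian symmetric spaces]
{Classification of infinite-dimensional Riemannian symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every simply connected Riemannian symmetric space modeled on a Hilbert space is the product of a flat factor, a factor with nonnegative curvature operator, and a factor with nonpositive curvature operator. This answers a question of Duchesne and completes the classification in the separable case. As an application, the separable simply connected symmetric spaces of nonpositive curvature are admissible in the sense of Gong, Wu, and Yu. We also show that a negatively curved homogeneous Hilbert manifold need not be admissible.
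\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sectionIntr}

This paper extends \'E.~Cartan's classification of the simply connected Riemannian symmetric spaces to manifolds modeled on Hilbert spaces. By a \emph{Riemannian manifold} we mean a connected smooth Hilbert manifold with a smooth metric that defines the topology of each tangent space. It is \emph{symmetric} if every point is fixed by an isometry whose differential there is $-\1$. We prove that a simply connected symmetric space of any dimension is a product $M_0\times M_+\times M_-$, where $M_0$ is a Hilbert space and the curvature operators of $M_+$ and $M_-$ are nonnegative and nonpositive, respectively (Theorem~\ref{split}). In the separable case it follows that the irreducible spaces are those on Cartan's list, ten classical families built from Hilbert--Schmidt operators, and the duals of these families (Theorem~\ref{class}).

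In finite dimensions the splitting is the first step of the theory, and it is obtained by diagonalizing the Killing form against the metric \cite{He01}. In infinite dimensions there is no Killing form, and this first step has been missing although the later ones are available. The separable simple $L^*$-algebras were classified by Schue \cite{Sc60}, \cite{Sc61} in the complex case and by Balachandran, de~la~Harpe, and Unsain \cite{Ba72}, \cite{Ha71}, \cite{Un72} in the real case. Kaup \cite{Ka81} classified the Hermitian symmetric Hilbert manifolds by Jordan theoretic methods. The closest earlier work is that of Duchesne \cite{Du15}. He attached an $L^*$-algebra to each symmetric space whose curvature operator is \emph{assumed} to have a fixed sign, classified the separable simply connected spaces of that kind, and asked whether every symmetric space decomposes into such pieces. To our knowledge it was open even whether a symmetric space of nonpositive sectional curvature has nonpositive curvature operator. In nonassociative algebra the same obstacle appears as the existence problem for $L^*$-envelopes of Lie triple systems \cite{CM01}.

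A further motivation comes from the Novikov conjecture. A separable Hilbert--Hadamard space is \emph{admissible} if it contains an increasing sequence of closed convex subsets, each isometric to a finite-dimensional Hadamard manifold, with dense union. Gong, Wu, and Yu \cite{GWY21} proved the rational strong Novikov conjecture for countable groups acting properly on such spaces; see \cite{GWWY24} for a coarse version. They report that Gromov asked which spaces are admissible, and they single out two open questions. Is every infinite-dimensional symmetric space admissible? Is every complete simply connected Hilbert manifold of nonpositive curvature admissible? For Riemannian symmetric spaces we answer the first question affirmatively (Theorem~\ref{adm}). The second has a negative answer (Proposition~\ref{rough}).

Our method comes from Belti\c t\u a's construction of Iwasawa decompositions for Banach-Lie groups \cite{Be09}. There the root spaces are replaced by the local spectral subspaces of a single derivation $\ad X_0$ (see also \cite{BS01}), and the Lie algebra is assumed to be elliptic, so that one can average along one-parameter groups. In Section~\ref{sectionSpec} we use the spectral subspaces to separate the real spectrum of $\ad x$ from its imaginary spectrum. This shows that the sectional curvature of an irreducible space does not change sign. In Section~\ref{sectionEll} we \emph{deduce} a form of ellipticity from the sign of the sectional curvature, using Ekeland's version of the Hopf--Rinow theorem. Averaging along several noncommuting one-parameter groups then gives the sign of the curvature operator. The facts we quote from the geometry of Hilbert manifolds are collected in Appendix~\ref{App}.

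\subsection*{Manifolds without finite-dimensional approximations}

We first show what can happen without symmetry. The example is a solvable group of the kind studied in \cite{Hei74}, except that the derivation defining it has continuous spectrum. Our sign convention is that $\ip{R(x,y)y}{x}$ is the sectional curvature when $x,y$ are orthonormal.

\begin{proposition}\label{rough}
Let $\varepsilon>0$ and let $A$ be a self-adjoint operator without eigenvalues on a nonzero separable real Hilbert space $\Hc$, with $\1\le A\le(1+\varepsilon)\1$. Endow $M=\R\times\Hc$ with the metric $\de s^2+\Vert\ee^{sA}\de v\Vert^2$. Then:
\begin{itemize}
\item[$\bullet$] $M$ is homogeneous, complete, and simply connected, and its sectional curvature lies in $[-(1+\varepsilon)^2,-1]$;
\item[$\bullet$] $M$ has no totally geodesic submanifold of finite dimension $\ge3$, and it is not admissible.
\end{itemize}
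\end{proposition}

\begin{proof}
The maps $(s,v)\mapsto(s+t,\ee^{-tA}v+w)$ form a transitive group of isometries. So $M$ is complete, and it suffices to work at the origin. Put $n=\partial/\partial s$. The slices $\{s\}\times\Hc$ are flat and have the constant shape operator $A$. For $u,v,w\in\Hc$, the Gauss, Codazzi, and Riccati equations give
\[
R(u,v)w=\ip{Au}{w}Av-\ip{Av}{w}Au,\qquad R(u,v)n=0,\qquad R(u,n)n=-A^2u.
\]
If $X=an+u$ and $Y=bn+v$, then
\[
\ip{R(X,Y)Y}{X}=-\Vert A(av-bu)\Vert^2-\Vert A^{1/2}u\wedge A^{1/2}v\Vert^2,
\]
while $\Vert X\wedge Y\Vert^2=\Vert av-bu\Vert^2+\Vert u\wedge v\Vert^2$. This proves the curvature bounds.

Let $V$ be the tangent space at the origin of a totally geodesic submanifold of finite dimension $\ge3$. Then $R(V,V)V\subseteq V$, and $V_0=V\cap\Hc$ has dimension $\ge2$. Given $u\in V_0$, choose $v\in V_0\setminus\{0\}$ with $\ip{Au}{v}=0$. Then $R(u,v)v=-\ip{Av}{v}Au$, hence $Au\in V_0$. Thus $A$ leaves $V_0$ invariant and has an eigenvalue, a contradiction.

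Suppose that $M_1\subseteq M_2\subseteq\cdots$ is a sequence as in the definition of admissibility, and pick $p\in M_1$. By Lemma~\ref{convex}, all the $M_n$ lie in $\exp_p(V)$ for one subspace $V$ of dimension $\le2$. This is a proper closed subset of $M$, so the union is not dense.
\end{proof}

\section{Spectral decompositions for curvature triples}\label{sectionSpec}

In this section we decompose the tangent space of a symmetric space into irreducible pieces, and we prove that the sectional curvature has a fixed sign on each piece. No separability is assumed.

\subsection*{Preliminaries on spectral subspaces}

The spectrum of an operator on a real Banach space means the spectrum of its complexification. The next lemma is the rule for brackets of spectral subspaces (compare \cite{BS01}), in a form that follows from Rosenblum's argument \cite{Ro56}.

\begin{lemma}\label{rule}
Let $\delta$ be a bounded derivation of a Banach-Lie algebra $\gg$. Let $\hg_1,\hg_2,\hg_3$ be closed $\delta$-invariant subspaces, and put $\sigma_j=\sigma(\delta|_{\hg_j})$. Let $\pi\colon\gg\to\hg_3$ be a bounded projection that commutes with $\delta$. If $(\sigma_1+\sigma_2)\cap\sigma_3=\emptyset$, then $\pi[\hg_1,\hg_2]=\{0\}$.
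\end{lemma}

\begin{proof}
We may complexify. On the Banach space of bounded bilinear maps $\beta\colon\hg_1\times\hg_2\to\hg_3$ consider the operators
\[
L_1\beta=\beta(\delta\,\cdot,\cdot),\qquad L_2\beta=\beta(\cdot,\delta\,\cdot),\qquad L_3\beta=\delta\circ\beta.
\]
They commute and $\sigma(L_j)\subseteq\sigma_j$. Hence $L_3-L_1-L_2$ is invertible. It annihilates $\pi[\cdot,\cdot]$, because $\delta$ is a derivation.
\end{proof}

\subsection*{Curvature triples and their Lie algebras}

\begin{definition}\label{triple}
A \emph{curvature triple} is a real Hilbert space $\pg$ with a bilinear map $D\colon\pg\times\pg\to\Bc(\pg)$ such that $\Vert D(x,y)\Vert\le C\Vert x\Vert\Vert y\Vert$ for some $C>0$, and such that for all $x,y,z\in\pg$:
\begin{itemize}
\item[(j)] $D(x,y)=-D(y,x)=-D(x,y)^*$;
\item[(jj)] $D(x,y)z+D(y,z)x+D(z,x)y=0$;
\item[(jjj)] every operator $T=D(u,v)$ satisfies
\begin{equation}\label{der}
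[T,D(x,y)]=D(Tx,y)+D(x,Ty).
\end{equation}
\end{itemize}
The \emph{dual} triple is $(\pg,-D)$. A \emph{subtriple} is a closed subspace $\qg$ with $D(\qg,\qg)\qg\subseteq\qg$. Isomorphisms of triples are required to be isometric.
\end{definition}

The tangent space of a symmetric space, with $D=-R$, is a curvature triple (Theorem~\ref{sym}). As for any curvature tensor, (j) and (jj) imply
\begin{equation}\label{pair}
\ip{D(x,y)z}{w}=\ip{D(z,w)x}{y}.
\end{equation}

\begin{notation}\label{not}
The following objects are attached to a curvature triple.
\begin{itemize}
\item[$\bullet$] The \emph{Jacobi operators} $R_xy=D(x,y)x$ are self-adjoint by \eqref{pair}. Nonnegative sectional curvature means that $R_x\ge0$ for all $x$.
\item[$\bullet$] Let $\kg_0$ be the linear span of the operators $D(x,y)$. By \eqref{pair}, the formula
\begin{equation}\label{B}
B(D(x,y),T)=\ip{Tx}{y}\qquad(x,y\in\pg,\ T\in\kg_0)
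\end{equation}
defines a nondegenerate symmetric bilinear form on $\kg_0$. To say that the \emph{curvature operator} is nonnegative means that $B\ge0$, that is,
\[
\sum_{i,j=1}^n\ip{D(x_i,y_i)x_j}{y_j}\ge0
\]
for all finite families of vectors. The case $n=1$ is the condition on the sectional curvature. Nonpositivity is defined in the same way.
\item[$\bullet$] Let $\dg$ be the space of all skew-adjoint $T\in\Bc(\pg)$ that satisfy \eqref{der}. Then $\gg=\dg\oplus\pg$ is a Banach-Lie algebra, with the commutator on $\dg$ and with $[T,x]=Tx$ and $[x,y]=D(x,y)$. The map $\theta(T+x)=T-x$ is an automorphism of $\gg$. For $x\in\pg$ and $T\in\dg$ we have
\begin{equation}\label{adsq}
(\ad x)^2|_{\pg}=-R_x,\qquad(\ad x)^2T=-D(x,Tx).
\end{equation}
\item[$\bullet$] The \emph{flat part} is $\pg_0=\{x\in\pg\mid D(x,\cdot)=0\}$. By \eqref{pair}, it is the common kernel of the operators in $\kg_0$.
\end{itemize}
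\end{notation}

\subsection*{Ideals and irreducible triples}

An \emph{ideal} of $\pg$ is a closed $\kg_0$-invariant subspace. The triple is \emph{irreducible} if $D\ne0$ and its only ideals are $\{0\}$ and $\pg$. In that case $\pg_0=\{0\}$ and $\dim\pg\ge2$.

If $I$ is an ideal, then so is $I^\perp$. We have $D(I,I^\perp)=\{0\}$ by \eqref{pair}, and then $D(I,I)I^\perp=\{0\}=D(I^\perp,I^\perp)I$ by (jj). Consequently the ideals of $I$ are ideals of $\pg$. Moreover, if $\pg$ is an orthogonal sum of ideals with projections $P_j$, then
\begin{equation}\label{sum}
D(x,y)z=\sum_jD(P_jx,P_jy)P_jz.
\end{equation}

\begin{proposition}\label{atomic}
Every curvature triple is an orthogonal sum $\pg=\pg_0\oplus\bigoplus_i\pg_i$ of its flat part and of irreducible ideals. The summands are uniquely determined.
\end{proposition}

\begin{proof}
Choose a maximal orthogonal family $\{\pg_i\}$ of minimal nonzero ideals in $\pg_0^\perp$. Let $I$ be the orthogonal complement of their sum in $\pg_0^\perp$, and suppose that $I\ne\{0\}$. Then there are unit vectors $x,y,z,w\in I$ with $c=\ip{D(x,y)z}{w}\ne0$.

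Fix $\varepsilon>0$. Since $I$ contains no minimal ideal, each nonzero ideal in $I$ splits into arbitrarily many nonzero orthogonal ideals. So it contains a nonzero ideal whose projection $P$ satisfies $\Vert Px\Vert\le\varepsilon$. By Zorn's lemma, $I$ is an orthogonal sum of ideals with this property. Now \eqref{sum} gives
\[
|c|\le C\varepsilon\sum_j\Vert P_jy\Vert\Vert P_jz\Vert\le C\varepsilon.
\]
As $\varepsilon$ is arbitrary, this is a contradiction.

For uniqueness, let $I$ and $I'$ be distinct minimal ideals in $\pg_0^\perp$. Then $D(I,I)I'\subseteq I\cap I'=\{0\}$. Hence the orthogonal projection of $I'$ to $I$ lies in $\pg_0$, and so it is zero. Thus the $\pg_i$ are all the minimal ideals in $\pg_0^\perp$.
\end{proof}

\subsection*{The sign of the sectional curvature}

\begin{proposition}\label{semidef}
If $\pg$ is irreducible and $x\in\pg$, then $R_x\ge0$ or $R_x\le0$.
\end{proposition}

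\begin{proof}
Put $\delta=\ad x$. It maps $\dg$ into $\pg$ and $\pg$ into $\dg$. Recall that $ab$ and $ba$ have the same nonzero spectrum. So for every closed subspace $\hg$ invariant under $\delta$ and $\theta$, formula \eqref{adsq} gives
\begin{equation}\label{spec}
\sigma(\delta^2|_{\hg})\cup\{0\}=\sigma(-R_x|_{\hg\cap\pg})\cup\{0\}.
\end{equation}
In particular $\sigma(\delta)\subseteq\R\cup\ie\R$.

Let $E$ be the spectral measure of $R_x$. For $\varepsilon>0$ define
\[
Y_\varepsilon=\Ran E((\varepsilon^2,\infty)),\quad
Z_\varepsilon=\Ran E((-\infty,-\varepsilon^2)),\quad
W_\varepsilon=\Ran E([-\varepsilon^2,\varepsilon^2]),
\]
and
\[
\yg_\varepsilon=\delta Y_\varepsilon\oplus Y_\varepsilon,\qquad
\zg_\varepsilon=\delta Z_\varepsilon\oplus Z_\varepsilon,\qquad
\wg_\varepsilon=\{T\in\dg\mid\delta T\in W_\varepsilon\}\oplus W_\varepsilon.
\]
These three subspaces of $\gg$ are invariant under $\delta$ and $\theta$. The operator $\delta^2=-R_x$ is invertible on $Y_\varepsilon$ and on $Z_\varepsilon$. Therefore $\delta$ is bounded below on these spaces, all three subspaces are closed, and $\delta$ is invertible on $\yg_\varepsilon$ and on $\zg_\varepsilon$.

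For every $T\in\dg$ there is a unique $v\in Y_\varepsilon\oplus Z_\varepsilon$ with $\delta(T-\delta v)\in W_\varepsilon$. It follows that
\begin{equation}\label{three}
\gg=\yg_\varepsilon\dotplus\zg_\varepsilon\dotplus\wg_\varepsilon.
\end{equation}
The corresponding projections are bounded and commute with $\delta$. By \eqref{spec},
\[
\sigma(\delta|_{\yg_\varepsilon})\subseteq\{\lambda\in\ie\R\mid|\lambda|\ge\varepsilon\},\qquad
\sigma(\delta|_{\zg_\varepsilon})\subseteq\{\lambda\in\R\mid|\lambda|\ge\varepsilon\},
\]
and $\sigma(\delta|_{\wg_\varepsilon})\subseteq\{\lambda\in\C\mid|\lambda|\le\varepsilon\}$.

We apply Lemma~\ref{rule} twice. First, the sum of a nonzero imaginary number and a nonzero real number is not in $\sigma(\delta)$. Taking $\hg_3=\gg$ we get
\begin{equation}\label{comm}
(\forall\eta,\varepsilon>0)\qquad[\yg_\eta,\zg_\varepsilon]=\{0\}.
\end{equation}
Second, let $\varepsilon=\eta/3$. Every point of $\sigma(\delta|_{\yg_\eta})+\sigma(\delta|_{\wg_\varepsilon})$ has imaginary part of modulus at least $2\varepsilon$. So $[\yg_\eta,\wg_\varepsilon]$ has no components in $\zg_\varepsilon$ or $\wg_\varepsilon$; that is, $[\yg_\eta,\wg_\varepsilon]\subseteq\yg_\varepsilon$. Together with \eqref{three} and \eqref{comm}, this yields
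\[
[\gg,\yg_\eta]\subseteq\yg_\varepsilon+[\yg_\varepsilon,\yg_\varepsilon].
\]

Let $\ig$ be the Lie subalgebra generated by $\bigcup_{\eta>0}\yg_\eta$. By the last inclusion it is an ideal of $\gg$, and by \eqref{comm} it commutes with every $\zg_\varepsilon$. If $R_x\le0$ fails, then some $Y_\eta$ is nonzero, so the closure of $\ig\cap\pg$ is a nonzero ideal of $\pg$. By irreducibility it contains $x$. Hence $\delta Z_\varepsilon=\{0\}$, which forces $Z_\varepsilon=\{0\}$ for all $\varepsilon>0$. Thus $R_x\ge0$.
\end{proof}

The computation in the next proof is of the kind used by Kostrikin for ad-nilpotent elements \cite{Ko90}.

\begin{lemma}\label{nil}
If $R_x=0$, then $x\in\pg_0$.
\end{lemma}

\begin{proof}
Put $\delta=\ad x$, so that $\delta^2\pg=\{0\}$. Let $T\in\kg_0$, $\tau=\ad T$, and $S=\delta^2T\in\dg$. Then
\[
\ad S=\delta^2\tau-2\delta\tau\delta+\tau\delta^2.
\]
For $v\in\pg$ this gives $Sv=-2\delta\tau\delta v$ and $(\ad S)\delta v=\delta^2\tau\delta v$. Since $\delta T\in\pg$, we have $[x,S]=\delta^2(\delta T)=0$, so $\ad S$ commutes with $\delta$. Therefore
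\[
\delta^2\tau\delta v=\delta(Sv)=-2\delta^2\tau\delta v,
\]
whence $\delta(Sv)=0$ and $S^2v=-2\delta\tau\delta(Sv)=0$. A skew-adjoint operator with square zero vanishes, so $S=0$. By \eqref{B} and \eqref{adsq},
\[
\Vert Tx\Vert^2=B(D(x,Tx),T)=-B(S,T)=0.\qedhere
\]
\end{proof}

\begin{theorem}\label{sign}
In an irreducible curvature triple, either $R_x\ge0$ for all $x$, or $R_x\le0$ for all $x$.
\end{theorem}

\begin{proof}
The sets $\{x\ne0\mid R_x\ge0\}$ and $\{x\ne0\mid R_x\le0\}$ are closed in $\pg\setminus\{0\}$. They cover it by Proposition~\ref{semidef}, and they are disjoint by Lemma~\ref{nil}. Since $\dim\pg\ge2$, the set $\pg\setminus\{0\}$ is connected.
\end{proof}

\section{Ellipticity and the sign of the curvature operator}\label{sectionEll}

In this section we pass from the sectional curvature to the curvature operator. If $\pg_0=\{0\}$, we denote by $G$ the simply connected Banach-Lie group with Lie algebra $\gg$, and by $K$ its connected Lie subgroup with Lie algebra $\dg$ (see Theorem~\ref{sym}(b)). We write $\xi_{\pg}$ for the $\pg$-component of $\xi\in\gg$.

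\subsection*{Bounded adjoint orbits}

In an elliptic Banach-Lie algebra (\cite{Ne02}, \cite{Be09}) the relevant one-parameter groups of inner automorphisms are isometric. The following proposition is the version of that property which we need.

\begin{proposition}\label{ell}
Assume that $\pg$ is separable, $\pg_0=\{0\}$, and $R_x\ge0$ for all $x\in\pg$. Then every element of $\kg_0\oplus\pg$ has a bounded orbit under $\Ad(G)$.
\end{proposition}

\begin{proof}
Let $x,z\in\pg$, $T\in\dg$, and $s\in\R$. Summing the exponential series and using \eqref{adsq}, we obtain
\begin{equation}\label{jacobi}
\bigl(\ee^{s\ad x}(T+z)\bigr)_{\pg}
=\cos(s\sqrt{R_x})\,z-\frac{\sin(s\sqrt{R_x})}{\sqrt{R_x}}\,Tx.
\end{equation}

The Riemannian manifold $G/K$ is complete, and its geodesics through the base point are the curves $s\mapsto\exp(sx)K$. By Theorem~\ref{ekeland}, their union is dense. The quotient map is open, so $\exp(\pg)K$ is dense in $G$. Taking inverses, so is $K\exp(\pg)$.

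Fix $y\in\pg$. If $g=k\exp(x)$ with $k\in K$ and $x\in\pg$, then $(\Ad(g)y)_{\pg}=\Ad(k)\cos(\sqrt{R_x})y$. Since $\Ad(k)$ is orthogonal on $\pg$, density and continuity give
\begin{equation}\label{pbound}
(\forall g\in G)\qquad\Vert(\Ad(g)y)_{\pg}\Vert\le\Vert y\Vert.
\end{equation}

Now fix $g\in G$ and write $\Ad(g)y=T+z$. Let $x\in\pg$ be a unit vector and put $s=C^{-1/2}$. Applying \eqref{pbound} to $g$ and to $\exp(sx)g$, we deduce from \eqref{jacobi} that
\[
\Bigl\Vert\frac{\sin(s\sqrt{R_x})}{\sqrt{R_x}}\,Tx\Bigr\Vert\le2\Vert y\Vert.
\]
We have $0\le R_x\le C\1$, and $\sin(s\lambda)/\lambda\ge s/2$ for $0\le\lambda\le\sqrt C$. Hence $\Vert T\Vert\le4\sqrt C\Vert y\Vert$. Thus the orbit of $y$ is bounded. Finally $\Ad(g)D(x,y)=[\Ad(g)x,\Ad(g)y]$, so the elements of $\kg_0$ have bounded orbits as well.
\end{proof}

\subsection*{Averaging along one-parameter groups}

In \cite{Be09} a single bounded one-parameter group is averaged against an invariant mean. We have to treat several groups at once, and for that purpose we use Gaussian averages.

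\begin{theorem}\label{operator}
A curvature triple with nonnegative sectional curvature has nonnegative curvature operator. The same holds with ``nonpositive'' in place of ``nonnegative''.
\end{theorem}

\begin{proof}
By duality it suffices to prove the first assertion. The required inequality involves only finitely many vectors $x_1,\dots,x_n,y_1,\dots,y_n$. We may pass to the subtriple they generate, which is separable, and then to the orthogonal complement of its flat part. So we may assume that Proposition~\ref{ell} applies.

Define bounded linear maps
\[
\begin{aligned}
U&\colon\dg\to\pg^n,& UT&=(Tx_1,\dots,Tx_n),\\
W&\colon\pg^n\to\dg,& Wv&=\sum_{i=1}^nD(x_i,v_i),
\end{aligned}
\]
and let $A=UW$. By \eqref{B} we have $\ip{Av}{v'}=B(Wv,Wv')$. Hence $A$ is a self-adjoint operator on the Hilbert space $\pg^n$, and we must show that $A\ge0$.

Put $\Delta=\sum_i(\ad x_i)^2\in\Bc(\gg)$. By \eqref{adsq}, $\Delta$ leaves $\dg$ invariant and $\Delta|_{\dg}=-WU$. Therefore
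\begin{equation}\label{heat}
\ee^{-tA}Av=U\ee^{t\Delta}Wv\qquad(v\in\pg^n,\ t\ge0).
\end{equation}

Fix $v$, and let $\Omega\subseteq\gg$ be the closed convex hull of the orbit $\Ad(G)Wv$. This set is $\Ad(G)$-invariant, and it is bounded by Proposition~\ref{ell}. For $t>0$ we have
\[
\ee^{t(\ad x_i)^2}=\frac1{\sqrt{4\pi t}}\int_{\R}\ee^{-s^2/4t}\Ad(\exp(sx_i))\,\de s,
\]
where the integral converges in norm. So these operators map $\Omega$ into itself. By the Lie product formula, so does $\ee^{t\Delta}$.

It now follows from \eqref{heat} that $\sup_{t\ge0}\Vert\ee^{-tA}Av\Vert<\infty$ for every $v\in\pg^n$. If $A$ had negative spectrum, we could choose $a>0$ and a vector $v\ne0$ in the spectral subspace of $A$ for $(-\infty,-a]$. Then $\Vert\ee^{-tA}Av\Vert\ge a\ee^{ta}\Vert v\Vert$, which is unbounded. Hence $A\ge0$.
\end{proof}

We can now answer the question of \cite{Du15}.

\begin{theorem}\label{split}
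Every curvature triple is an orthogonal sum of ideals
\[
\pg=\pg_0\oplus\pg_+\oplus\pg_-,
\]
where $\pg_0$ is flat, $\pg_+$ has nonnegative curvature operator, and $\pg_-$ has nonpositive curvature operator.

Every simply connected Riemannian symmetric space $M$ is isometric to a product $M_0\times M_+\times M_-$. Here $M_0$ is a Hilbert space, and $M_+$ and $M_-$ are simply connected symmetric spaces with nonnegative and nonpositive curvature operator, respectively.
\end{theorem}

\begin{proof}
Use Proposition~\ref{atomic} and Theorem~\ref{sign}. Let $\pg_+$ be the closed sum of the irreducible ideals of nonnegative sectional curvature, and let $\pg_-$ be the closed sum of the remaining ones. By \eqref{sum}, the sectional curvature is nonnegative on $\pg_+$ and nonpositive on $\pg_-$. The first assertion then follows from Theorem~\ref{operator}.

Now let $\pg$ be the triple of $M$. By Theorem~\ref{sym}(b) there are simply connected symmetric spaces $M_\pm$ with triples $\pg_\pm$. The product $\pg_0\times M_+\times M_-$ is a simply connected symmetric space with triple $\pg$. By Theorem~\ref{sym}(c) it is isometric to $M$.
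\end{proof}

\section{Classical $L^*$-algebras and the classification}\label{sectionClass}

In this section we identify the separable irreducible triples. Once the sign of the curvature operator is known, the route through $L^*$-algebras is that of \cite{Du15}. We include the argument for completeness.

\begin{definition}\label{Lstar}
A real \emph{$L^*$-algebra} is a real Hilbert space $\Lg$ with a bounded Lie bracket and an isometric linear involution $a\mapsto a^*$ such that $[a,b]^*=-[a^*,b^*]$ and
\[
\ip{[a,b]}{c}=\ip{b}{[a^*,c]}\qquad(a,b,c\in\Lg).
\]
It is \emph{simple} if it is not abelian and has no nontrivial closed ideals. Its \emph{self-adjoint part} $\{x\in\Lg\mid x^*=x\}$ is a curvature triple, with $D(x,y)z=[[x,y],z]$.
\end{definition}

\begin{definition}\label{classical}
Let $\Hc$ be a separable infinite-dimensional complex Hilbert space. Let $J$ and $\widetilde J$ denote conjugate-linear isometries of $\Hc$ with $J^2=\1$ and $\widetilde J^2=-\1$, and let $V$ denote a self-adjoint unitary operator. When two of these operators occur together, they are assumed to commute.

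The \emph{classical $L^*$-algebras} consist of the Hilbert--Schmidt operators $x$ on $\Hc$ that satisfy the conditions in the table below. They carry the operator adjoint and the inner product $\operatorname{Re}\operatorname{Tr}(xy^*)$. The last column gives the usual name of the associated symmetric space. The groups there consist of Hilbert--Schmidt perturbations of $\1$, and identity components are understood.
\[
\begin{array}{lll}
{\rm(A)}&\text{no condition}&{\rm GL}(\infty,\C)/{\rm U}(\infty)\\
{\rm(B)}&x=-Jx^*J^{-1}&{\rm O}(\infty,\C)/{\rm O}(\infty)\\
{\rm(C)}&x=-\widetilde Jx^*\widetilde J^{-1}&{\rm Sp}(\infty,\C)/{\rm Sp}(\infty)\\
{\rm(AI)}&xJ=Jx&{\rm GL}(\infty,\R)/{\rm O}(\infty)\\
{\rm(AII)}&x\widetilde J=\widetilde Jx&{\rm GL}(\infty,{\mathbb H})/{\rm Sp}(\infty)\\
{\rm(AIII)}&x^*V=-Vx&{\rm U}(q,\infty)/({\rm U}(q)\times{\rm U}(\infty))\\
{\rm(BI)}&\text{(B) and (AIII)}&{\rm O}(q,\infty)/({\rm O}(q)\times{\rm O}(\infty))\\
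{\rm(BII)}&\text{(B) and (AII)}&{\rm O}^*(\infty)/{\rm U}(\infty)\\
{\rm(CI)}&\text{(C) and (AI)}&{\rm Sp}(\infty,\R)/{\rm U}(\infty)\\
{\rm(CII)}&\text{(C) and (AIII)}&{\rm Sp}(q,\infty)/({\rm Sp}(q)\times{\rm Sp}(\infty))
\end{array}
\]
Here $0\le q\le\infty$. The value $q=0$ corresponds to $V=\pm\1$, and then the self-adjoint part is zero.
\end{definition}

We use the following known theorem: every separable infinite-dimensional simple real $L^*$-algebra is $*$-isomorphic to a classical one, by a map that preserves the inner product up to a positive factor. See \cite{Sc60}, \cite{Sc61}, \cite{Ba72}, \cite{Ha71}, \cite{Un72}, or Theorems 7.18 and 7.19 in \cite{Be06}.

\begin{lemma}\label{envelope}
An irreducible curvature triple $\pg$ with $B\le0$ is the self-adjoint part of a simple $L^*$-algebra. This algebra is separable if $\pg$ is.
\end{lemma}

\begin{proof}
Since $B$ is nondegenerate, $-B$ is an inner product on $\kg_0$. Denote its norm by $|\cdot|$. From \eqref{B} we get $|D(x,y)|\le\sqrt C\Vert x\Vert\Vert y\Vert$, and then $\Vert T\Vert\le\sqrt C|T|$ for $T\in\kg_0$.

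Let $T,S\in\kg_0$ with $S\ne0$. By \eqref{der} and \eqref{B}, the operator $\ad T$ is skew-symmetric on $\kg_0$. Hence the numbers $a_m=|(\ad T)^mS|$ satisfy $a_m^2\le a_{m-1}a_{m+1}$, and so $a_m\ge a_0(a_1/a_0)^m$. On the other hand,
\[
(\ad T)^mD(x,y)=\sum_{j=0}^m\binom mjD(T^jx,T^{m-j}y),
\]
so that $a_m\le c\,(2\Vert T\Vert)^m$ with $c$ independent of $m$. As in \cite{La54}, it follows that
\[
|[T,S]|\le2\Vert T\Vert\,|S|\le2\sqrt C\,|T|\,|S|.
\]

Thus the bracket of $\kg_0\oplus\pg$ extends continuously to the Hilbert space completion $\Lg=\kg\oplus\pg$. Put $(T+x)^*=-T+x$. The skew-symmetry of $\ad T$ and formula \eqref{B} show that $\Lg$ is an $L^*$-algebra. It is separable if $\pg$ is. If $T+y$ is central, then $y\in\pg_0=\{0\}$, and $T\perp\kg_0$ by \eqref{B}. So the center is trivial.

Let $\ig$ be a closed ideal of $\Lg$. Then $\ig^\perp$ is also an ideal, and $[\ig,\ig^\perp]=\{0\}$. For $a\in\ig$, $b\in\ig^\perp$, and $c\in\Lg$ we have $\ip{[a^*,b]}{c}=\ip{b}{[a,c]}=0$. Hence the component of $a^*$ in $\ig^\perp$ is central, and so it vanishes. Therefore $\ig$ and $\ig^\perp$ are invariant under the involution, and $\pg=(\ig\cap\pg)\oplus(\ig^\perp\cap\pg)$. By irreducibility, one of $\ig$ and $\ig^\perp$ contains $\pg$. Since $\pg$ generates a dense subalgebra, that ideal is $\Lg$.
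\end{proof}

\begin{theorem}\label{class}
Passing to the curvature triple gives a bijection from the isometry classes of separable simply connected Riemannian symmetric spaces onto the isomorphism classes of finite or countable orthogonal sums
\[
\pg_0\oplus\bigoplus_i\pg_i
\]
with the following properties:
\begin{itemize}
\item[$\bullet$] $\pg_0$ is a separable Hilbert space with $D=0$;
\item[$\bullet$] each $\pg_i$ is either the triple of a finite-dimensional irreducible symmetric space of compact or noncompact type or, up to duality and a positive factor in the inner product, the nonzero self-adjoint part of a classical $L^*$-algebra;
\item[$\bullet$] the norms of the maps $D$ on the summands are uniformly bounded.
\end{itemize}
\end{theorem}

\begin{proof}
Decompose a separable triple as in Proposition~\ref{atomic}. The finite-dimensional summands are covered by Cartan's theory \cite{He01}. If $\pg_i$ is infinite-dimensional, then by Theorems \ref{sign} and~\ref{operator} either $\pg_i$ or its dual has $B\le0$. Lemma~\ref{envelope} and the classification of $L^*$-algebras then identify it. So the triple of a separable symmetric space has the stated form.

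Conversely, every sum as in the statement is a curvature triple, with $D$ given by \eqref{sum}. By Theorem~\ref{sym}(b), applied to the complement of the flat part, it is the triple of a simply connected symmetric space. That space is separable, being a connected Riemannian manifold modeled on a separable Hilbert space. It is unique by Theorem~\ref{sym}(c).
\end{proof}

\section{Admissibility of symmetric spaces}\label{sectionAdm}

This short section settles the first question of \cite{GWY21} for Riemannian symmetric spaces. The approximating subspaces come from the finite-rank truncations that are also used in \cite{Be09}.

\begin{theorem}\label{adm}
Every separable simply connected Riemannian symmetric space $M$ of nonpositive sectional curvature is an admissible Hilbert--Hadamard space.
\end{theorem}

\begin{proof}
Consider first a classical $L^*$-algebra $\Lg$. The operators among $J$, $\widetilde J$, $V$ that define it generate a finite group. So there is an increasing sequence of finite-rank orthogonal projections $P_n$ that commute with them and converge strongly to $\1$. The spaces $P_n\Lg P_n$ form an increasing sequence of finite-dimensional $*$-subalgebras of $\Lg$, and $P_nxP_n\to x$ in the Hilbert--Schmidt norm for every $x\in\Lg$. Their self-adjoint parts are finite-dimensional subtriples with dense union in the self-adjoint part of $\Lg$.

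By Theorem~\ref{class}, every summand of the triple $\pg=T_oM$ therefore has an increasing sequence of finite-dimensional subtriples with dense union. Let $\qg_n$ be the sum of the $n$-th terms of these sequences over the first $n$ summands. By \eqref{sum}, the $\qg_n$ form such a sequence for $\pg$ itself.

By Theorem~\ref{CH}, $M$ is a Hilbert--Hadamard space and $\exp_o$ is a diffeomorphism. Hence the sets $M_n=\exp_o(\qg_n)$ are closed and increasing, and their union is dense. By Theorem~\ref{sym}(d), each $M_n$ is totally geodesic, so it is a finite-dimensional Hadamard manifold. Any two of its points are joined by a geodesic of $M_n$, which is the unique geodesic of $M$ between them. So $M_n$ is convex and isometrically embedded.
\end{proof}

\begin{corollary}
The rational strong Novikov conjecture holds for every countable group with a metrically proper isometric action on a space $M$ as in {\rm Theorem~\ref{adm}}.
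\end{corollary}

\begin{proof}
Theorem~1.1 in \cite{GWY21} gives this conclusion for such actions on any admissible Hilbert--Hadamard space.
\end{proof}

\begin{remark}
In \cite{GWY21} the term ``symmetric space'' is also applied to certain spaces of $L^2$-maps that are not Riemannian Hilbert manifolds. We make no claim about that wider class.
\end{remark}

\appendix

\section{Auxiliary facts on Hilbert manifolds}\label{App}

We state here the known results used above. General references are \cite{Kl95} and \cite{Lan01}. A homogeneous Riemannian manifold is complete as a metric space, since all its closed balls of some fixed radius are complete.

\begin{theorem}[Ekeland \cite{Ek78}]\label{ekeland}
Let $M$ be a separable Riemannian manifold that is complete as a metric space, and let $o\in M$. The points that can be joined to $o$ by a minimal geodesic are dense in $M$.
\end{theorem}

\begin{theorem}[Cartan--Hadamard; see \cite{Lan01}, \cite{GWY21}]\label{CH}
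Let $M$ be a complete simply connected Riemannian manifold of nonpositive sectional curvature. Then each map $\exp_p$ is a diffeomorphism, and any two points are joined by a unique geodesic, which is minimal. Moreover, $M$ is a Hilbert--Hadamard space, that is, a complete ${\rm CAT}(0)$ space whose tangent cones embed isometrically in Hilbert spaces.
\end{theorem}

The next theorem collects the basic Lie theory of symmetric spaces, which carries over to Hilbert manifolds without any curvature assumption. See \cite{Kl95}, \cite{Lan01}, \cite{Ne02}, \cite{Klo09}, and \cite{Du15}.

\begin{theorem}\label{sym}
The following assertions hold.
\begin{itemize}
\item[(a)] A Riemannian symmetric space is homogeneous and has parallel curvature tensor. Each tangent space, with $D=-R$, is a curvature triple.
\item[(b)] Let $\pg$ be a curvature triple with $\pg_0=\{0\}$. There is a simply connected Banach-Lie group $G$ with Lie algebra $\gg=\dg\oplus\pg$. Let $K$ be the identity component of the fixed group of the involution of $G$ induced by $\theta$. Then $G/K$, with the invariant metric defined by the inner product of $\pg$, is a simply connected Riemannian symmetric space with triple $\pg$. Its geodesics through the base point are the curves $s\mapsto\exp(sx)K$ with $x\in\pg$.
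\item[(c)] Simply connected Riemannian symmetric spaces with isomorphic curvature triples are isometric.
\item[(d)] If $M$ is a simply connected symmetric space of nonpositive sectional curvature and $\qg\subseteq T_oM$ is a finite-dimensional subtriple, then $\exp_o(\qg)$ is a totally geodesic submanifold.
\end{itemize}
\end{theorem}

Concerning the existence of $G$ in (b), note that a central element $T+y$ of $\gg$ satisfies $Tx=0$ and $D(y,x)=0$ for all $x\in\pg$, and hence it is zero. Thus $\ad\colon\gg\to\Bc(\gg)$ is injective, and $\gg$ is the Lie algebra of a Banach-Lie group by \cite{EK64}.

\begin{lemma}\label{convex}
Let $M$ be as in {\rm Theorem~\ref{CH}}, and let $N\subseteq M$ be a convex subset that is isometric to a finite-dimensional Hadamard manifold. Then $N$ is a totally geodesic submanifold, and $N=\exp_p(T_pN)$ for every $p\in N$.
\end{lemma}

\begin{proof}
The geodesics of $N$ are geodesics of $M$. Sending the initial velocity in $N$ to the initial velocity in $M$ defines a map $\iota\colon T_pN\to T_pM$. It preserves lengths and angles, because these are determined by the distance. So $\iota$ is a linear isometry. The inclusion of $N$ in $M$ equals $\exp_p^M\circ\,\iota\circ(\exp_p^N)^{-1}$. It is therefore a smooth isometric embedding that takes geodesics to geodesics.
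\end{proof}

\end{document}
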